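# The Betti direction and small points on curves in abelian schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal A\to S$ be an abelian scheme of relative dimension $g\ge2$ over a curve defined over $\overline{\mathbb Q}$. The relative Bogomolov conjecture predicts that a curve generating $\mathcal A$ has only finitely many points of small Néron–Tate height. We prove this unless the endomorphism algebra of the geometric generic fiber is $\mathbb Q$, or is imaginary quadratic of signature $(r,r+1)$. In particular, the rank one case of Zhang's 1998 conjecture on small specializations holds for every simple family of even dimension with a non-scalar endomorphism. The main point is that a skew endomorphism forces the derivative of the Betti map into an algebraic hyperplane, in the Lie algebra either of $\mathcal A$ or of an extension of $\mathcal A$ by $\mathbb G_m$. A transcendence argument turns this hyperplane into a height gap.

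## 1. Introduction

Fix a smooth irreducible curve $S$ over $\overline{\mathbb Q}$ and an abelian scheme $\pi\colon\mathcal A\to S$ of relative dimension $g\ge2$. Write $A$ for the geometric generic fiber. A symmetric relatively ample line bundle $L$ defines a fiberwise Néron–Tate height $\hat h$ on $\mathcal A(\overline{\mathbb Q})$.

An irreducible curve $X\subseteq\mathcal A$ dominating $S$ is said to **generate** $\mathcal A$ if no point of its geometric generic fiber lies in a proper algebraic subgroup of $A$. Masser and Zannier [MZ] showed that such a curve has finitely many torsion points. Gao and Habegger [GH] proved the corresponding statement in every dimension, building on Gao's study of the Betti map [G1]. We are concerned with the analogue for small points.

**Conjecture** (relative Bogomolov for curves, [DGH, Conjecture 1.2]). *If $X$ generates $\mathcal A$, then $\{x\in X(\overline{\mathbb Q}):\hat h(x)\le c\}$ is finite for some $c>0$.*

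For simple non-isotrivial $A$ this is the rank one case of a conjecture of Zhang [Z2, §4]. The isotrivial case follows from the theorem of Ullmo and Zhang [U, Z1]. DeMarco and Mavraki [DM] treated fibered products of elliptic surfaces, and Kühne [K] extended their result to subvarieties of any dimension. These two proofs compare the equilibrium measures of different factors. When $A$ has Picard number one, there is only one such measure.

**Theorem 1.1.** *The conjecture holds for $\mathcal A\to S$, except possibly in the following two cases:*

- (a) $\operatorname{End}(A)=\mathbb Z$;
- (b) *$g=2r+1$, and $\operatorname{End}(A)\otimes\mathbb Q$ is an imaginary quadratic field acting on $\operatorname{Lie}A$ with multiplicities $r$ and $r+1$.*

The base may be complete, nothing is assumed about reduction, and the result applies to all generating curves. We do not settle (a) and (b), so the theorem falls short of the whole conjecture.

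### 1.1. Two consequences

Let $h$ be a Weil height on $S$ attached to a divisor of degree one on its smooth completion.

**Corollary 1.2.** *Let $A$ be simple, non-isotrivial and of even dimension, with $\operatorname{End}(A)\neq\mathbb Z$. For each non-torsion section $\sigma$ there is $c>0$ such that*
$$\hat h(\sigma(s))\ge c\max\{1,h(s)\}$$
*for all but finitely many $s\in S(\overline{\mathbb Q})$.*

This follows from Theorem 1.1 and Silverman's limit formula, recalled in §2. It covers simple families of Weil type and simple families with definite quaternion multiplication.

Theorem 1.1 also applies to the Jacobian of every one-parameter family of curves $y^n=f(x)$, with $n\ge3$ and $f$ squarefree of degree at least $5$. For composite $n$ the Jacobian is not simple. For prime $n\ge5$ its endomorphism algebra contains $\mathbb Q(\zeta_n)$. For $n=3$ the two multiplicities of $\mathbb Q(\zeta_3)$ differ by at least $2$.

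### 1.2. The Betti direction

Suppose that $X$ is the image of a section $\sigma$. The derivative of the Betti map along $\sigma$ is a vector $v(s)\in\operatorname{Lie}\mathcal A_s$, which we call the **Betti direction**. It depends real-analytically on $s$. For a curve, non-degeneracy in the sense of [G1] says that $v$ is not identically zero. We need to know where $v$ points.

We call $v$ **confined** if it lies in an algebraic hyperplane of $\operatorname{Lie}\mathcal A$, or if its natural lift to a certain extension of $\mathcal A$ by $\mathbb G_m$ does so. The precise condition is Definition 3.2.

**Theorem 1.3.** *Assume that $A$ has Picard number one and that $\sigma$ is a non-torsion section with confined Betti direction. Then the conjecture holds for $\sigma(S)$.*

Here is the idea. Translate $L$ by $N\sigma$ and add a small fraction of $N^2\sigma^*L$. For large $N$, sections of the resulting line bundle grow very slowly along long holomorphic discs in the direction $v$. Their derivatives in that direction are therefore small. If all derivatives have the same weight, this does not outweigh the loss in the other directions. An algebraic hyperplane containing $v$ allows us to take three times as many derivatives along it as across it, and then the gain wins.

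### 1.3. Sources of the ideas

The reduction to Picard number one follows the strategy of [DM] and [K]. The link between the Betti map and the Kodaira–Spencer map is due to André, Corvaja and Zannier [ACZ].

The extensions by $\mathbb G_m$ that we use are those carrying the Ribet sections of [JR] and [BE]. The comparison of an algebraic connection with a unitary one is suggested by Bost and Künnemann [BK].

Auxiliary sections were applied to Bogomolov's problem by David and Philippon [DP]. Rescaling the base until a section becomes a line is a device of Xie and Yuan [XY]. Our use of the Demailly–Păun theorem for irrational Kähler classes is modeled on the work on ball packings in [LMS] and [EV].

### 1.4. Outline of the paper

In §2 we fix notation and list the results on heights that we use. In §3 we prove that the Betti direction is confined in Picard number one, outside (a) and (b). In §4 we deduce Theorem 1.1 from Theorem 1.3.

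The remaining sections prove Theorem 1.3. An asymptotically sharp multiplicity estimate is established for one fiber in §5 and for the family in §6. Taylor coefficients are bounded in §7, and §8 compares the two by counting sections.

## 2. Convention and notation

### 2.1. The setting

The conjecture is unaffected by finite base change and by removing finitely many fibers. So we assume that:

- $X=\sigma(S)$ for a section $\sigma$;
- $S$ is affine, with an étale coordinate $t$;
- $L$ is rigidified along the zero section;
- all endomorphisms of $A$ extend to $\mathcal A$;
- everything is defined over a totally imaginary number field $k$.

We shrink $S$ finitely many more times without comment. Analytic constructions refer to an embedding $k\subset\mathbb C$. We normalize $dd^c\log|f|=[\operatorname{div}f]$, write line bundles additively, and put $\chi=(L_A^g)/g!$. The Rosati involution is denoted by $\dagger$.

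### 2.2. Adelic line bundles

By [YZ, §6.1], the canonical metrics on the fibers make $L$ a nef adelic line bundle. For a section $x$, let $\operatorname{tr}_x$ be translation by $x$. Put
$$M=\sigma^*L,\qquad P_x=\operatorname{tr}_x^*L-L-\pi^*x^*L,$$
with the induced metrics. The theorem of the cube respects these metrics. In particular, $P_x$ is additive in $x$.

The curvature $\omega$ of $L$ is the Betti form. Let $\mu=\sigma^*\omega$. Its total mass $d$ is the geometric degree of $M$, that is, the Néron–Tate height of $\sigma$ over the function field.

A section of an adelic line bundle is called **$B$-bounded** if its norm is at most $B$ at all complex points and at most $1$ at all non-archimedean points of the Berkovich space over $\mathbb Z$. The latter include the valuations that are trivial on $k$.

We use three known results.

**(H1)** *Hilbert–Samuel formula* [YZ, §5.2]. Let $\mathcal L$ be a nef adelic line bundle on $\mathcal A$, with geometric self-intersection number $\operatorname{vol}(\mathcal L)>0$. Let $c>0$. As $n\to\infty$,
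$$\log\#\{e^{cn}\text{-bounded sections of }n\mathcal L\}\ \ge\ (1+o(1))\,[k:\mathbb Q]\,c\operatorname{vol}(\mathcal L)\,\frac{n^{g+2}}{(g+1)!}.$$
This is the formula for the arithmetic volume, applied after multiplying the archimedean metrics by $e^{-c}$. Sets of bounded sections are finite.

**(H2)** *Equidistribution* [YZ, §6.2]. If $d>0$ and $s_i$ are distinct points with $\hat h(\sigma(s_i))\to0$, then their Galois orbits equidistribute to $\mu/d$, for each embedding of $k$.

**(H3)** *Silverman's formula* [S]. We have $\hat h(\sigma(s))/h(s)\to d$ as $h(s)\to\infty$. Hence the points in (H2) have bounded height, and their degrees tend to infinity.

## 3. Betti direction and Kodaira–Spencer map

Let $V$ be the local system $H_1(\mathcal A_s,\mathbb Z)$, and let $\mathcal V$ be the corresponding de Rham bundle with its Gauss–Manin connection $\nabla$. Then $\operatorname{Lie}\mathcal A=\mathcal V/F^0$. The polarization gives a flat alternating form $\langle\ ,\ \rangle$ on $\mathcal V$. The subbundle $F^0$ is Lagrangian, and is thus dual to $\operatorname{Lie}\mathcal A$.

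The operator $\nabla_{\partial_t}$ induces the Kodaira–Spencer map $\kappa\colon F^0\to\operatorname{Lie}\mathcal A$, which commutes with endomorphisms. Let $\beta\in\operatorname{End}(A)\otimes\mathbb R$. Differentiating $\langle\beta x,x'\rangle=0$ for sections $x,x'$ of $F^0$ gives
$$\langle\beta\kappa x,x'\rangle=\langle\beta^\dagger\kappa x',x\rangle.\tag{3.1}$$

Locally, $\sigma$ has a real-analytic logarithm $b(t)\in V_{\mathbb R}$. The Betti direction is
$$v=\partial_tb\bmod F^0.$$
It is the vertical part of $d\sigma(\partial_t)$ with respect to the fibers of the Betti map.

Let $H_s$ be the positive Hermitian form on $\operatorname{Lie}\mathcal A_s$ with $\omega|_{\mathcal A_s}=dd^cH_s$. We regard $(1,1)$-forms as Hermitian forms, so that $dd^cf$ has value $\partial_{\mathbf w}\partial_{\bar{\mathbf w}}f$ on $\mathbf w$. The value of $\omega$ on a tangent vector is then $H$ of its vertical part. In particular $\mu(\partial_t)=H(v)$.

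Since $S$ is affine, $\sigma$ lifts to a section $\tilde\sigma$ of the universal vector extension, which is analytically $\mathcal V/V$. Let $\tilde z$ be the local logarithm of $\tilde\sigma$ with $\tilde z\equiv b\bmod F^0$. The derivative $\nabla_{\partial_t}\tilde z$ is an algebraic section of $\mathcal V$ over $k$; see [BP, Appendix]. Put
$$u=\tilde z-b\in F^0,\qquad v_0=\nabla_{\partial_t}\tilde z\bmod F^0.$$

**Lemma 3.1.** *We have $v=v_0-\kappa(u)$. Adding an algebraic section $x$ of $F^0$ to $\tilde\sigma$ adds $\kappa(x)$ to $v_0$.*

*Proof.* Differentiate $b=\tilde z-u$ and reduce modulo $F^0$. The second assertion is the definition of $\kappa$. ∎

Let $P$ be a rigidified line bundle on $\mathcal A$ that is fiberwise algebraically trivial. On each fiber it has a unique flat unitary connection. An algebraic connection on $P$ relative to $S$ differs from this one by a linear form $\ell_s$ on $\operatorname{Lie}\mathcal A_s$.

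**Definition 3.2.** The Betti direction is **confined** if one of the following holds, with data defined over $k$ and with the stated identity valid for every embedding of $k$.

- **(C0)** There is a nonzero algebraic linear form on $\operatorname{Lie}\mathcal A$ that vanishes on $v$.
- **(C1)** There are an endomorphism $\alpha$, with $\alpha^\dagger=-\alpha$ and $\alpha^2=-a$ for an integer $a>0$, and an algebraic relative connection on $P_{\alpha\sigma}$, such that $\ell(v)=0$.

**Proposition 3.3.** *If $A$ has Picard number one and is in neither case (a) nor case (b), then $v$ is confined.*

*Proof.* The symmetric elements of $\operatorname{End}(A)\otimes\mathbb Q$ are the rational numbers. By Albert's classification, this algebra is an imaginary quadratic field or a definite quaternion algebra over $\mathbb Q$. Choose a nonzero endomorphism $\alpha$ with $\alpha^\dagger=-\alpha$. Then $\alpha^2=-a$ for an integer $a>0$.

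By (3.1), the form $\langle\alpha\kappa x,x'\rangle$ on $F^0$ is alternating. So the generic rank of $\kappa$ is even.

*Case $\operatorname{rank}\kappa\le g-2$.* Some nonzero algebraic linear form vanishes on $v_0$ and on the image of $\kappa$. Lemma 3.1 gives (C0).

*Case $\operatorname{rank}\kappa=g$.* By Lemma 3.1 we may choose $\tilde\sigma$ so that $v_0=0$.

The universal vector extension of the dual abelian scheme classifies line bundles with a relative connection. In each fiber, its maximal compact subgroup consists of the unitary connections; see [MM] and [BK]. The homomorphism $\phi_L\circ\alpha$ lifts to the universal extensions. It sends $\tilde\sigma$ to an algebraic connection on $P_{\alpha\sigma}$, and it sends the class of $b$ to the unitary connection. Hence $\ell$ is a constant multiple of $\langle\,\cdot\,,\alpha u\rangle$. Now
$$\langle v,\alpha u\rangle=-\langle\kappa u,\alpha u\rangle=\langle\alpha\kappa u,u\rangle=0,$$
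which is (C1).

*Case $\operatorname{rank}\kappa=g-1$.* Then $g$ is odd, so no quaternion algebra acts on $\operatorname{Lie}A$. The imaginary quadratic field has multiplicities $(r,r')$ on $\operatorname{Lie}A$ and $(r',r)$ on $F^0$. Thus $r+r'-1\le2\min(r,r')$. This is case (b), which was excluded. ∎

## 4. Reduction to Picard number one

The fundamental group of $S(\mathbb C)$ acts on $V_{\mathbb R}$ by affine maps, in such a way that $b$ and the affine subspace $\tilde z+F^0$ are equivariant. Let $\mathcal G$ be the identity component of the Zariski closure of its image.

Let $\mathcal B$ be the smallest abelian subscheme modulo which $\sigma$ is, after a finite base change, the sum of a torsion section and a constant section. By André's monodromy theorem, the translations in $\mathcal G$ are exactly those by $H_1(\mathcal B_s)$. See [A], or [G2, §8] together with [G1, §5.1].

If $\mathcal B\ne\mathcal A$, the constant section is not torsion, because $\sigma$ generates $\mathcal A$. Its height is a positive constant, and so $\hat h(\sigma(s))$ has a positive lower bound. For the rest of the paper we may therefore assume that
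$$\mathcal G\text{ contains all translations.}\tag{4.1}$$
Then $b$ is not constant. Hence $d>0$ and $v\ne0$ almost everywhere.

**Proposition 4.1.** *The conjecture holds if $A$ has Picard number at least two.*

*Proof.* Suppose that there is a sequence as in (H2). It is also small for a second polarization, not proportional to $L$. By (H2) the two Betti measures are proportional. So there is a nonzero symmetric $\beta\in\operatorname{End}(A)\otimes\mathbb R$ with $\langle\beta\,\partial_tb,\partial_{\bar t}b\rangle=0$.

Since $\partial_{\bar t}b=-\partial_{\bar t}u$ lies in $F^0$, this reads $\langle\beta v,\partial_{\bar t}u\rangle=0$. Define a polynomial on $F^0_t$ by
$$Q_t(x)=\langle\beta v_0,x\rangle-\tfrac12\langle\beta\kappa x,x\rangle .$$
By (3.1) and Lemma 3.1, its differential at $u(t)$ is $\langle\beta v,\cdot\,\rangle$. Therefore $Q_t(u(t))$ is holomorphic in $t$.

For $t,t'$ in the universal cover, define $u(t,t')\in F^0_t$ by
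$$\tilde z(t)-u(t,t')\in\overline{\tilde z(t')+F^0_{t'}}.$$
This function is meromorphic in $(t,\bar t')$, and $u(t,t)=u(t)$. By the identity theorem, $Q_t(u(t,t'))$ is independent of $t'$.

Fix $t$. For an affine map $\gamma$, define $u_\gamma\in F^0_t$ by
$$\tilde z(t)-u_\gamma\in\gamma\bigl(\overline{\tilde z(t)+F^0_t}\bigr).$$
The function $\gamma\mapsto Q_t(u_\gamma)$ is rational and is regular at all translations. It is constant on the monodromy group wherever it is defined, hence constant on $\mathcal G$.

If $\gamma$ is translation by $x\in F^0_t$, then $u_\gamma=u(t)-x$. So $Q_t$ is constant by (4.1), and $\beta v=0$. It follows that $\beta b$ is constant, and thus $\beta\gamma b(t)=\beta b(t)$ for all $\gamma\in\mathcal G$. By (4.1) this forces $\beta=0$, a contradiction. ∎

By Propositions 3.3 and 4.1, Theorem 1.1 follows from Theorem 1.3.

## 5. Singularities of currents on one fiber

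In this section $(A_0,L)$ is a polarized complex abelian variety of dimension $g\ge2$ and Picard number one. Let $H$ be its Hermitian form, and let $v\in\operatorname{Lie}A_0$ be nonzero. Decompose $z=z^\parallel+z^\perp$ orthogonally, with $z^\parallel\in\mathbb Cv$. For $\eta\ge0$ put
$$\omega_\eta=dd^c\bigl(H(z^\perp)+\eta H(z^\parallel)\bigr).$$

**Lemma 5.1.** *There is $c>0$ such that $\omega_0^i\cdot Z\ge c\,L^i\cdot Z$ for every effective cycle $Z$ of dimension $i<g$.*

*Proof.* The class of $Z$ in $\bigwedge^{2i}H_1(A_0,\mathbb R)$ is the integral of its unit tangent $2i$-vectors. After dividing by the volume, it lies in the convex hull of the unit complex $i$-planes, which is compact.

If the lemma fails, we get in the limit a nonzero class $\zeta$ in this hull, fixed by the Hodge group, with $\omega_0^i\cdot\zeta=0$. It is a convex combination of planes that contain $v$. Hence $\{x:x\wedge\zeta=0\}$ is a nonzero invariant subspace of $H_1(A_0,\mathbb R)$. It is a proper subspace because $i<g$.

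On the other hand, the Hodge group is reductive, and its commutant $\operatorname{End}(A_0)\otimes\mathbb R$ is a division algebra because the Picard number is one. So $H_1(A_0,\mathbb R)$ is irreducible, a contradiction. ∎

We consider a group $G$ of dimension $p$, with a compactification $Y$, of one of two kinds.

- If $p=g$, then $G=Y=A_0$. By convention $\Delta=0$, and $\|\xi\|=1$ for $\xi\in G$.
- If $p=g+1$, then $G$ is the complement of the zero section in $P^{-1}$, where $P\in\operatorname{Pic}^0(A_0)$ is **not torsion** and carries its flat metric. Here $Y$ is the associated $\mathbb P^1$-bundle and $\Delta$ is its section at infinity. Note that $\Delta^2\equiv0$.

Let $(x_1,\dots,x_{p-1},y)$ be local coordinates at the origin of $G$.

**Proposition 5.2.** *Fix $\theta\ge1$. The following holds for all small enough $\delta>0$. Put $\eta=\theta\delta^{g+p}$. Let $\psi\not\equiv-\infty$ be an $\omega_\eta$-plurisubharmonic function on $G$ such that*
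$$\psi(\xi)\le\delta\log^+\|\xi\|+O(1)\ \text{ on }G,\qquad \psi\le\tau\log\max\{|x_i|,|y|^{1/3}\}+O(1)\ \text{ near }0.\tag{5.1}$$
*Then $\tau\le(3\,p!\,\chi\theta)^{1/p}\delta^{2}$.*

*Proof.* The class $\Omega=\omega_\eta+\delta\Delta$ is Kähler, and $\Omega^p=p!\,\chi\theta\,\delta^{2p}$. Put $\tau_0=(3\Omega^p)^{1/p}\asymp\delta^2$. We must prove $\tau\le\tau_0$.

**Step 1.** *For small $\delta$, every irreducible $Z\subset Y$ of dimension $0<i<p$ satisfies*
$$\Omega^i\cdot Z\ge\tau_0^i\operatorname{mult}_0Z.\tag{5.2}$$

We may assume $0\in Z$. The multiplicity of an effective cycle is bounded by a constant times its degree for the ample class $L+\Delta$. If $i<g$, apply Lemma 5.1 to the images of $Z$ and $\Delta\cdot Z$ in $A_0$. This gives
$$\Omega^i\cdot Z\gg\delta\,(L+\Delta)^i\cdot Z\gg\delta\operatorname{mult}_0Z,$$
and (5.2) follows.

It remains to treat hypersurfaces when $p=g+1$. Write $Z\equiv lL+l'\Delta$ with $l,l'\ge0$. If $l=0$, then $Z$ misses both boundary sections, so $P$ becomes trivial on a finite cover of $A_0$ and is torsion. Thus $l>0$, and so $l\gg1$.

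Let $m=\operatorname{mult}_0Z$. Some invariant vector field is not tangent to $Z$. It defines a nonzero section of $\mathcal O(Z)|_Z$, whose divisor has multiplicity at least $m(m-1)$ at $0$. Hence
$$m(m-1)\ll Z^2\cdot(L+\Delta)^{g-1}\ll l(l+l'),$$
and $m\ll l+\sqrt{ll'}$. On the other hand,
$$\Omega^g\cdot Z\gg\delta l+\eta l'\gg\sqrt{\delta\eta}\,\bigl(l+\sqrt{ll'}\bigr)\gg\delta^{g+1}m.$$
Since $g+1<2g$, this proves (5.2).

**Step 2.** Let $I=(x_1,\dots,x_{p-1})^3+(y)$. Its Samuel multiplicity is $3^{p-1}$. As $I$ contains the cube of the maximal ideal, its multiplicity $e(I;Z)$ on a subvariety $Z$ of dimension $i$ is at most $3^i\operatorname{mult}_0Z$.

Embed the blow-up $Y'$ of $I$ in the product of $Y$ and a projective space. Let $E$ be its exceptional divisor. For small $\lambda_0>0$, the class $\Omega-\lambda_0E$ is the restriction of a Kähler class.

We use the Demailly–Păun theorem [DPa] in the form proved by Collins and Tosatti [CT]. Let $Y'$ be a compact subvariety of a Kähler manifold with Kähler class $\Omega_1$, and let $\Omega_2$ be a real $(1,1)$-class. Suppose that $\Omega_2^j\Omega_1^{\dim Z-j}\cdot Z>0$ for all irreducible $Z\subseteq Y'$ and all $1\le j\le\dim Z$. Then $\Omega_2$ is Kähler on a neighborhood of $Y'$.

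Take $\Omega_1=\Omega-\lambda_0E$ and $\Omega_2=\Omega-\lambda E$, where $\lambda_0<\lambda<\tau_0/3$. The intersection numbers are positive on subvarieties of $E$, because $-E$ is ample there. On the strict transform of an $i$-dimensional $Z\subseteq Y$ they equal
$$\Omega^i\cdot Z-\lambda^j\lambda_0^{i-j}e(I;Z).$$
This is positive by (5.2) if $Z\ne Y$, and by the definition of $\tau_0$ if $Z=Y$. So $\Omega-\lambda E$ is nef on a resolution of $Y'$.

By (5.1), the function $\psi$ defines a closed positive current in the class $\Omega$, whose pull-back dominates $(\tau/3)[E]$. Intersecting the difference with $(\Omega-\lambda E)^{p-1}$ gives
$$\Omega^p\ge(\tau/3)(3\lambda)^{p-1}.$$
Let $\lambda\to\tau_0/3$. ∎

## 6. Multiplicity estimate in the family

From now on we are under the hypotheses of Theorem 1.3 and (4.1).

### 6.1. The group and its coordinates

In case (C0), put $p=g$ and $G=\mathcal A$. Choose algebraic linear coordinates $(x_1,\dots,x_{g-1},y)$ on $\operatorname{Lie}\mathcal A$ with $y(v)=0$. By convention $P$ is trivial and $\ell=0$.

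In case (C1), put $p=g+1$ and $P=P_{\alpha\sigma}$. Let $G$ be the complement of the zero section in $P^{-1}$. Choose algebraic linear coordinates $x_1,\dots,x_g$ on $\operatorname{Lie}\mathcal A$. Let $\mathbf e$ be the frame of $\exp^*P$ that is fiberwise horizontal for the algebraic connection and equals the rigidification at $0$. We choose the sign of $\ell$ so that
$$\|\mathbf e(z)\|=e^{\operatorname{Re}\ell(z)}.$$
The last coordinate of $\xi\in G$ is defined by $\xi(\mathbf e)=e^y$.

In both cases $(x,y,t)$ are coordinates on the fiberwise universal cover of $G$. We give **weight $1$ to each $x_i$ and weight $3$ to $y$**.

### 6.2. The sections

Let $\delta$ be the inverse of a large integer, and put $\eta=\delta^{g+p}$. Let $N$ be a large multiple of $1/\eta$. Define
$$\mathcal L=\operatorname{tr}_{N\sigma}^*L+\eta N^2\pi^*M=L+NP_\sigma+(1+\eta)N^2\pi^*M.$$
This adelic line bundle is nef. The geometric self-intersection $L^{g+1}$ vanishes, as one sees by pulling back by $[2]$. Hence
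$$\operatorname{vol}(\mathcal L)=(g+1)!\,\chi\,\eta N^2d.\tag{6.1}$$

In case (C1) we have $(N\pm\alpha)^\dagger(N\pm\alpha)=N^2+a$. So, up to torsion,
$$\mathcal L\pm P=\operatorname{tr}_{(N\pm\alpha)\sigma}^*L+(\eta N^2-a)\,\pi^*M.\tag{6.2}$$
For large $N$ these two bundles are also nef, with positive volume.

For $n\ge1$ put $J=(p-g)\lfloor\delta n\rfloor$. By a **tuple** we mean a family $\Phi=(\Phi_j)_{0\le j\le J}$ with $\Phi_j\in H^0(\mathcal A,n\mathcal L+jP)$. It is $B$-bounded if every $\Phi_j$ is. We view it as the section
$$\Phi(\xi)=\sum_j\xi^{\otimes j}(\Phi_j)$$
of the pull-back of $n\mathcal L$ to $G$. Its **order** is the least weight of a monomial in $(x,y)$ that occurs in its Taylor expansion along the unit section.

Betti coordinates add under translation. So for a vertical vector $\mathbf w$ and $\zeta\in\mathbb C$,
$$(\operatorname{tr}_{N\sigma}^*\omega)\Bigl(\mathbf w+\frac\zeta N\partial_t\Bigr)=H(\mathbf w+\zeta v)+O(1/N),\tag{6.3}$$
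locally uniformly and with all derivatives. On the right, $\mathbf w$ stands for its image in $\operatorname{Lie}\mathcal A$.

**Proposition 6.1.** *Fix $\epsilon>0$ and put*
$$\tau=(1+\epsilon)(3\,p!\,\chi)^{1/p}\delta^2.$$
*Let $\delta$ be small enough, and let $N$ be large in terms of $\delta$. Then for every $n$, each nonzero tuple with bounded norms on $\mathcal A(\mathbb C)$ has order at most $\tau n$.*

*Proof.* For almost every $s\in S(\mathbb C)$, the fiber $G_s$ and the vector $v(s)$ satisfy the hypotheses of §5. Let $S_\delta$ be the set of such $s$ for which Proposition 5.2, with $\theta=1+\epsilon$, holds for all parameters at most $\delta$. As $\delta\to0$, these sets increase to a set of full measure. Fix $\delta$ so small that
$$S_\delta\text{ has outer }\mu\text{-measure greater than }d/(1+\epsilon).\tag{6.4}$$
Suppose that, for arbitrarily large $N$, there is a counterexample $\Phi$, with $n$ depending on $N$.

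**Step 1: normalization along the base.** Put
$$\phi_N(s)=\frac1n\log\max_j\max_{\mathcal A_s}\|\Phi_j\|.$$
Over a disc, $\mathcal A$ is covered by the holomorphic sections $\gamma-N\sigma$, where $\gamma$ has constant Betti coordinates. Along each of them $\mathcal L$ has curvature $\eta N^2\mu$, and $P$ is flat by (6.2). Thus
$$\nu_N=N^{-2}dd^c\phi_N+\eta\mu$$
is a positive measure.

As $\phi_N$ is bounded above, $\nu_N$ extends to a positive measure of mass $\eta d$ on the completion of $S$. After passing to a subsequence, $\nu_N\to\nu$. Write the absolutely continuous part of $\nu$ as $f\mu$. Then
$$\int f\,d\mu\le\eta d.\tag{6.5}$$

**Step 2: a limit on $G$.** Put $\psi_N=\frac1n\log\|\Phi\|-\phi_N$. We ignore the finitely many fibers on which $\Phi$ vanishes identically.

On each other fiber, $\psi_N$ is $\omega$-plurisubharmonic and $\psi_N\le\delta\log^+\|\xi\|+1$. By Cauchy's inequality, its maximum on $\{\|\xi\|=1\}$ is at least $0$. Compactness of normalized quasi-plurisubharmonic functions on $Y_s$ now shows that $(\psi_N)$ is bounded in $L^2_{\rm loc}(G)$. Let $\psi$ be a weak limit of a subsequence.

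The Schwarz lemma on the unit polydisc gives
$$\psi_N\le\tau\log\max\{|x_i|,|y|^{1/3}\}+O(1),$$
uniformly in $N$ and locally uniformly in $s$. So $\psi$ satisfies both bounds of (5.1) almost everywhere.

**Step 3: curvature of the limit.** The Poincaré–Lelong formula gives
$$dd^c\psi_N+\operatorname{tr}_{N\sigma}^*\omega+N^2\nu_N\ge0.$$
Evaluate this on the constant vector field $\mathbf w+(\zeta/N)\partial_t$. Every $t$-derivative of $\psi_N$ carries a factor $1/N$, and so these terms tend to zero as distributions. By (6.3),
$$\partial_{\mathbf w}\partial_{\bar{\mathbf w}}\psi+H(\mathbf w+\zeta v)+|\zeta|^2\nu(\partial_t)\ge0.$$

Integrate against a countable dense family of nonnegative test functions in $(x,y)$, for a countable dense set of pairs $(\mathbf w,\zeta)$. Then take absolutely continuous parts in $t$. For almost every $s$ we obtain, for all $(\mathbf w,\zeta)$,
$$\partial_{\mathbf w}\partial_{\bar{\mathbf w}}\psi_s+H_s(\mathbf w+\zeta v)+f(s)H_s(\zeta v)\ge0.$$
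Choosing $\zeta v=-\mathbf w^\parallel$ gives $dd^c\psi_s+\omega_{f(s)}\ge0$. So $\psi_s$ agrees almost everywhere with an $\omega_{f(s)}$-plurisubharmonic function satisfying (5.1).

By (6.4) and (6.5), there is such a point $s\in S_\delta$ with $f(s)\le(1+\epsilon)\eta$. Proposition 5.2 yields $(1+\epsilon)^p\le1+\epsilon$, which is false. ∎

## 7. Bounds for Taylor coefficients

Keep $\tau$ as above, with $\epsilon\le1$. Put
$$T=\lfloor\tau n\rfloor\asymp\delta^2n,\qquad q=(1+\eta)nN^2.$$
We take $n$ large enough that $J+1\le e^T$.

Let $\Phi$ be a $B$-bounded tuple over $k$ of order at least $m$, where $m\le T$. Its part of weight $m$ has coefficients $c_{\mathbf i}\in H^0(S,qM)$, indexed by the monomials of weight $m$. They do not depend on the frame of $\mathcal L$ used to compute them.

### 7.1. A bound at every place

Embed $S$ as a closed subvariety of an affine space. We consider absolute values $w$ on extensions of $k$ that restrict to a place of $k$ or to the trivial absolute value. By a *radius* we mean a function
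$$r_w(s)=C_w^{-1}\max\{1,|s_1|_w,|s_2|_w,\dots\}^{-C}.$$
Here $C\ge0$, and $C_w\ge1$ depends only on $w|_k$. We require that $C_w=1$ except at finitely many places of $k$.

**Lemma 7.1.** *There is a radius such that*

1. $\|c_{\mathbf i}(s)\|_w\le r_w(s)^{-T}$ *if $w$ is non-archimedean;*
2. $\|c_{\mathbf i}(s)\|_w\le Be^{O(T)}(\delta\,r_w(s))^{-T}$ *if $w$ is archimedean.*

*The radius and the implied constant do not depend on $\delta$, $N$ or $n$.*

*Proof.* On an affine neighborhood $U$ of the zero section, choose relative étale coordinates $z'$ that agree with the exponential coordinates modulo terms of degree $4$. Choose frames $\mathbf f$ of $L$, $P_\sigma$ and $P$ on $U$ that extend the rigidifications. We take the frame of $P$ to agree with $\mathbf e$ modulo terms of degree $4$. These choices, and any shrinking of $S$ that they require, are made before $\delta$ is chosen.

By Eisenstein's theorem, finitely many given functions that are regular near the zero section have expansions in $z'$ whose coefficients of degree $i\ge1$ are bounded by $r^{-i}$, for a suitable radius $r$. Apply this to:

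- a set of generators of $\mathcal O(U)$;
- the coordinates $z'\circ[2]$;
- the units $[2]^*\mathbf f/\mathbf f^{4}$ for $L$, and $[2]^*\mathbf f/\mathbf f^2$ for $P_\sigma$ and $P$.

In particular, the polydisc $|z'|<r$ maps into $U_s$.

Let $w$ be non-archimedean, and replace $r$ by $r^2$. Then $[2]$ preserves each closed polydisc of radius less than $r$, and the units above have absolute value $1$ on it. There the function $\log\|\mathbf f\|$ is bounded, and composition with $[2]$ multiplies it by $4$ or by $2$. So it vanishes.

In these frames each $\Phi_j$ is therefore a power series bounded by $1$. In case (C1), define $y'$ by $\xi(\mathbf f)=1+y'$, so that $\Phi=\sum\Phi_j(1+y')^j$. This is bounded by $1$ for $|y'|\le1$. The change from $(x,y)$ to the primed coordinates adds only terms of higher weight, so it preserves the part of weight $m$. This proves (1).

Let $w$ be archimedean, with $r\le1/2$. Since the metrics are adelic, $\log\|\mathbf f\|=O(\log r^{-1})$ on the polydisc of radius $r/2$. The function $\log\|\mathbf f\|+H$ is pluriharmonic for $L$. The function $\log\|\mathbf f\|$ is pluriharmonic for $P$, with differential $\operatorname{Re}\ell$ at $0$. By the mean value formula and the gradient estimate, the coefficients of $H$ and $\ell$ are at most $r^{-O(1)}$.

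After shrinking the radius, we thus have $H\le1$ and $|\ell|\le1$ for $|x_i|,|y|\le r$. On $\operatorname{Lie}\mathcal A_s$ choose a frame of $\mathcal L$ with norm $e^{-H}$. On the polydisc of radius $\delta r$, the function representing $\Phi$ is then bounded by
$$(J+1)B\,e^{n\delta^2+2J\delta}=Be^{O(T)}.$$
Cauchy's inequality gives (2). ∎

### 7.2. A Schwarz lemma along the Betti direction

Define the polyradius
$$\varrho=(\delta\eta^{-1/2},\delta,\dots,\delta)\in\mathbb R_{>0}^p.$$

**Proposition 7.2.** *Let $K\subset S(\mathbb C)$ be a compact set on which $v$ does not vanish. Let $N$ be large in terms of $\delta$ and $K$, and let $s\in K$. After a unitary change of $x_1,\dots,x_{p-1}$ that depends only on $s$, the coefficients satisfy*
$$\|c_{\mathbf i}(s)\|\le Be^{O(T)}\varrho^{-\mathbf i}.$$
*The implied constant may depend on $K$, but not on $\delta$, $N$ or $n$.*

*Proof.* Choose the unitary change so that $v(s)$ lies on the first axis, with coordinate $v_1>0$. In case (C0) this is possible because $y(v)=0$.

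Write $t=t(s)+\zeta/N$, and let $(z,\zeta)$ range over a large fixed ball in $\operatorname{Lie}\mathcal A_s\times\mathbb C$. By (6.3), as $N\to\infty$ the curvature of $\mathcal L$ converges smoothly to $dd^c\varphi$, where
$$\varphi=H_s(z+\zeta v)+\eta H_s(\zeta v).$$
So $\mathcal L$ has a holomorphic frame of norm $e^{-\varphi+o(1)}$ on a slightly smaller ball. Also $\|\mathbf e\|=e^{\operatorname{Re}\ell_s(z)+o(1)}$. Both errors are uniform in $s\in K$. Take $N$ so large that they are at most $\delta^2$.

Let $F(x,y,\zeta)$ represent $\Phi$ in this frame, and put
$$\Psi(x,y)=F(x,y,-x_1/v_1).$$
With $\zeta=-x_1/v_1$, on the polydisc of polyradius $\varrho$ we have $z+\zeta v=O(\delta)$ and $\varphi=O(\delta^2)$. Since $\ell_s(v)=0$, we also have
$$\ell_s(z)=\ell_s(z+\zeta v)=O(\delta).$$
Hence $|\Psi|\le(J+1)Be^{O(n\delta^2+J\delta)}=Be^{O(T)}$ there.

For every $\zeta$, the series $F(\cdot,\cdot,\zeta)$ has no terms of weight less than $m$. So $\Psi$ and $F(\cdot,\cdot,0)$ have the same part of weight $m$. Apply Cauchy's inequality to $\Psi$. ∎

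## 8. Proof of Theorem 1.3

Suppose that there is a sequence of distinct points $s\in S(\overline{\mathbb Q})$ with $\hat h(\sigma(s))\to0$.

### 8.1. Choice of parameters

We make the following choices, in this order.

1. Put $\epsilon=1/(40p^3)$.
2. For each embedding of $k$, choose a compact set $K\subset\{v\ne0\}$ whose interior has $\mu$-measure greater than $(1-\epsilon)d$.
3. Choose $\delta$ small.
4. Choose $N$ so that Propositions 6.1 and 7.2 apply.
5. Take $s$ far along the sequence, put $k'=k(s)$, and let $n$ be the largest integer with
$$(1+\epsilon)\,nN^2d<[k':k].\tag{8.1}$$

By (H3), $n\to\infty$ along the sequence, and $o(1)$ refers to this limit. Constants in $O(\cdot)$ do not depend on $\delta$, $N$ or $s$.

We may assume that $q\,\hat h(\sigma(s))\le T$. Call an archimedean place of $k'$ *good* if the corresponding conjugate of $s$ lies in $K$. By (H2), we may assume that the good places have proportion at least $1-\epsilon$.

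Put $c=g\tau\log(1/\delta)$ and $B=e^{cn}$, so that $B\ge\delta^{-gT}$. The number of monomials of weight at most $T$ is
$$R\sim\frac{T^p}{3\,p!}\sim(1+\epsilon)^p\chi\,\delta^{2p}n^p.\tag{8.2}$$

Let $\mathcal S_m$ be the set of $2^mB$-bounded tuples over $k$ of order at least $m$. We estimate $\#\mathcal S_0$ in two ways.

### 8.2. Lower bound

Put $n'=\lceil2\delta n\rceil$. By (H1) and (6.2), there is $n_0$ such that, for all $i\ge n_0$, each of $i\mathcal L$ and $i(\mathcal L\pm P)$ has a nonzero $e^{ci}$-bounded section. Write
$$n'\mathcal L+jP=(j+n_0)(\mathcal L+P)+n_0(\mathcal L-P)+(n'-j-2n_0)\mathcal L.$$
For large $n$, this shows that $n'\mathcal L+jP$ has a nonzero $e^{cn'}$-bounded section for every $0\le j\le J$.

Multiply it by the $e^{c(n-n')}$-bounded sections of $(n-n')\mathcal L$. By (H1) and (6.1),
$$\log\#\mathcal S_0\ge(1+o(1))(J+1)\,[k:\mathbb Q]\,c\,\chi\eta N^2d\,\bigl((1-2\delta)n\bigr)^{g+2}.$$
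Now $(J+1)\eta\ge\delta^{2p}n^{p-g}$, and $(1-2\delta)^{g+2}\ge1-\epsilon$ for small $\delta$. With (8.1) and (8.2), we get
$$\frac{\log\#\mathcal S_0}{[k':\mathbb Q]}\ge\bigl(1-(p+3)\epsilon\bigr)R\log B.\tag{8.3}$$

### 8.3. Upper bound

Let $\Phi\in\mathcal S_m$, with $m\le T$. Apply Lemma 7.1(1) at the places of $k(S)/k$ lying outside $S$. By the degree formula, a nonzero $c_{\mathbf i}$ has at most $qd+O(T)$ zeros on $S$. For small $\delta$, this number is less than $[k':k]$ by (8.1). So $c_{\mathbf i}(s)=0$ implies $c_{\mathbf i}=0$.

Let $I_m$ be the image of $\mathcal S_m$ under $\Phi\mapsto(c_{\mathbf i}(s))_{\mathbf i}$. Two tuples with the same image differ by an element of $\mathcal S_{m+1}$. Proposition 6.1 says that $\mathcal S_{T+1}=\{0\}$. Hence
$$\#\mathcal S_0\le\prod_{m=0}^T\#I_m.\tag{8.4}$$

We bound $\#I_m$ by packing. The metrized line $(qM)_s$ has normalized degree $q\,\hat h(\sigma(s))\le T$. Since $h(s)$ is bounded, the normalized sum of $\log r_w(s)^{-1}$ over all places of $k'$ is $O(1)$. By Lemma 7.1(1) and the product formula, two distinct elements of $I_m$ differ, in some coordinate and at some archimedean place $w$, by more than $2a_w$. Here
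$$a_w=e^{-C_1T}r_w(s)^{-T},\qquad C_1=O(1).$$
So, in the product over the archimedean places, the polydiscs of radii $a_w$ centered at the elements of $I_m$ are disjoint.

At any archimedean place $w$, Lemma 7.1(2) puts these small polydiscs inside a polydisc with radii
$$Be^{O(T)}\delta^{-T}a_w.$$

At a good place we first make the unitary change of Proposition 7.2. On the space of coefficients it preserves volume, and it enlarges the small polydiscs by a factor at most $e^{O(T)}$. Moreover $B\varrho^{-\mathbf i}\ge1$, because $\delta\eta^{-1/2}\le\delta^{-g}$. So at a good place the small polydiscs lie inside a polydisc with radii
$$Be^{O(T)}\varrho^{-\mathbf i}a_w.$$

Among the $R$ monomials of weight at most $T$, the mean exponent of each $x_i$ is asymptotic to $T/(p+1)$. The mean exponent of $y$ is asymptotic to a third of that. Therefore
$$\sum_{\mathbf i}\log\varrho^{\mathbf i}\sim\frac{RT\log(1/\delta)}{p+1}\left(\Bigl(\frac{g+p}2-1\Bigr)-(p-2)-\frac13\right).$$
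The last factor equals $\frac23-\frac{p-g}2$, which is at least $\frac16$. This is where the weight of $y$ matters.

Compare volumes at the $[k':\mathbb Q]/2$ complex places, and use (8.4). We obtain
$$\frac{\log\#\mathcal S_0}{[k':\mathbb Q]}\le R\log B+\left(\epsilon-\frac{1-\epsilon}{6(p+1)}+o(1)\right)RT\log\frac1\delta+O(RT).\tag{8.5}$$

### 8.4. End of the proof

We have $\log B\sim gT\log(1/\delta)$. Combine (8.3) and (8.5), divide by $RT$, and pass to the limit along the sequence. This gives
$$\left(\frac{1-\epsilon}{6(p+1)}-\bigl(g(p+3)+1\bigr)\epsilon\right)\log\frac1\delta\le O(1).$$
The coefficient on the left is positive, since $2\le g\le p$ and $\epsilon=1/(40p^3)$. The right side does not depend on $\delta$. For small $\delta$ this is a contradiction. Theorem 1.3 follows, and with it Theorem 1.1. ∎
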